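# Manin's conjecture with a power saving for the $\mathbf D_5$ cubic surface over every number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Browning and Derenthal proved Manin's conjecture over $\mathbb Q$ for the split cubic surface with a $\mathbf D_5$ singularity, with error term $O(B(\log B)^5\log\log B)$. We prove an asymptotic formula $B\,\mathcal P(\log B)+O(B^{1-\delta})$ with $\deg\mathcal P=6$. It holds over every number field and for every anticanonical height given by a Hölder continuous adelic metric. We also continue the height zeta function past its pole and prove that the rational points equidistribute.

## 1. Introduction

Let $K$ be a number field of degree $n$, and let $X\subset\mathbb P^3_K$ be the surface
$$x_3x_0^2+x_0x_2^2+x_2x_1^2=0 .$$
It has one singular point, of type $\mathbf D_5$, and three lines. Let $U$ be the complement of the lines and $\widetilde X$ the minimal desingularisation, which has Picard rank $7$.

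### Previous results

The best known result for $X$ is due to Browning and Derenthal [BD]. For $K=\mathbb Q$ and the usual height they proved
$$\#\{P\in U(\mathbb Q):H(P)\le B\}=cB(\log B)^6+O\big(B(\log B)^5\log\log B\big),\tag{1}$$
as predicted by Manin [FMT] and Peyre [P].

For other cubic surfaces with rational double points, the following is known.

- The toric surface of type $3\mathbf A_2$ is covered over all number fields by Batyrev and Tschinkel [BT]. See de la Bretèche [Br] for a power saving over $\mathbb Q$.
- For type $\mathbf E_6$, de la Bretèche, Browning and Derenthal [BBD] obtained a power saving over $\mathbb Q$. Derenthal and Frei [DF] obtained the error term of (1) over imaginary quadratic fields.
- Asymptotic formulas over $\mathbb Q$, without a power saving, are due to Le Boudec [L1, L2] for types $2\mathbf A_2+\mathbf A_1$ and $\mathbf D_4$, and to Baier and Derenthal [BaD] for $\mathbf A_5+\mathbf A_1$. A recent preprint of Zhao [Z] treats $4\mathbf A_1$.

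Equidistribution over all number fields was recently proved for split quintic del Pezzo surfaces by Bernert, Derenthal and Wilsch [BDW].

### Statement of results

Throughout we write $z=y+x^2$. Then
$$U(K)=\{(1:x:y:-yz):x\in K,\ y\in K^\times\}.$$
The usual height is $\prod_vH_v$, where the absolute values are normalised for the product formula and
$$H_v(x,y)=\max(1,|x|_v,|y|_v,|yz|_v).$$

Fix a finite set $\Sigma$ of places. It must contain the infinite places, the primes above $2$, the ramified primes, and generators of the class group. For $P=(x,y)\in K_\Sigma^2=\prod_{v\in\Sigma}K_v^2$ put $|P|=\max_{v\in\Sigma}\max(|x|_v,|y|_v)$.

Call a bounded function $g:K_\Sigma^2\to\mathbb R$ *regular* if, for some $A\ge1$,
$$g(P)-g(P')\ll T^{-1}\quad\text{whenever } T\ge2,\ |P|\le T,\ |P-P'|\le T^{-A}.\tag{2}$$
Hölder continuous functions on $\prod_{v\in\Sigma}\widetilde X(K_v)$ are regular. Indeed, the inclusion of the $(x,y)$-plane in $\widetilde X\subset\mathbb P^N$ is given by polynomials with no common zero, and their maximum is $\gg(1+|P|)^{-O(1)}$ by the Nullstellensatz.

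Given a regular $g$, put
$$H_\Sigma=e^{g}\prod_{v\in\Sigma}H_v,\qquad H=H_\Sigma\prod_{\mathfrak p\notin\Sigma}H_{\mathfrak p}.$$
For suitable $\Sigma$, every smooth adelic metric on the anticanonical bundle of $\widetilde X$ gives a height of this form.

We write $p=N\mathfrak p$ and $\sigma=\Re s$. The symbols $\zeta$ and $L(\cdot,\chi)$ denote the Dedekind and Hecke functions *with the Euler factors in $\Sigma$ removed*, and $r_\Sigma$ is the residue of $\zeta$ at $1$. Additive measures are self-dual for the standard character $\psi=\prod\psi_v$ of $\mathbb A/K$, where $\mathbb A$ is the adele ring.

**Theorem.** *Let $g$ and $\varphi$ be regular, with $\varphi\ge0$. There is $\delta>0$ such that the following hold.*

1. *The series $\mathcal Z(s)=\sum_{P\in U(K)}\varphi(P)H(P)^{-s}$ converges for $\sigma>1$. The function $(s-1)^7\mathcal Z(s)$ extends holomorphically to $\sigma>1-\delta$, with polynomial growth in vertical strips.*
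2. *There is a polynomial $\mathcal P$ of degree at most $6$ such that, for $B\ge2$,*
$$\sum_{P\in U(K),\ H(P)\le B}\varphi(P)=B\,\mathcal P(\log B)+O(B^{1-\delta}).$$
*Its coefficient of degree $6$ is $\tau/230400$, where*
$$\tau=r_\Sigma^7\int_{K_\Sigma^2}\frac{\varphi\,dx\,dy}{H_\Sigma}\ \prod_{\mathfrak p\notin\Sigma}\Big(1-\frac1p\Big)^7\Big(1+\frac7p+\frac1{p^2}\Big).$$
3. *Let $w=\varphi H_\Sigma^{-s}$, and let $\mathcal M_w$ be the explicit function (17). Then $\mathcal Z-\mathcal M_w$ has at most a simple pole at $s=1$. This determines every coefficient of $\mathcal P$ except the constant one.*

The number $\tau$ is the integral of $\varphi$ against Peyre's Tamagawa measure, and $\alpha(\widetilde X)=1/230400$ by [BD]. So for $\varphi=1$ the leading constant is Peyre's. The case $K=\mathbb Q$, $g=0$, $\varphi=1$ sharpens (1) to a complete expansion with a power saving. We do not compute $\delta$; the proof gives a very small value.

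Continuous functions on $\widetilde X(\mathbb A)$ are uniform limits of Hölder functions that depend on finitely many places. Approximating the weight and the height from above and below gives:

**Corollary.** *For every number field $K$ and every adelic metric on the anticanonical bundle of $\widetilde X$, the Manin–Peyre asymptotic formula holds for $U(K)$. Moreover $U(K)$ is equidistributed in $\widetilde X(\mathbb A)$ for the Tamagawa measure.*

To my knowledge, $X$ is the first non-toric cubic surface with rational double points for which the conjecture is proved over every number field.

### Method

We use adelic Poisson summation in place of a universal torsor. For equivariant compactifications this technique is due to Batyrev–Tschinkel [BT] and Chambert-Loir–Tschinkel [CT]. Tanimoto and Tschinkel [TT] combine its additive and multiplicative forms. Our surface is not such a compactification, but its local heights are short combinations of boxes in $(x,y)$ and boxes in $(x,z)$.

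The zero frequency in $x$ is evaluated with Hecke $L$-functions (§5). The other frequencies give quadratic Gauss sums, as in [BD], and square-root cancellation in these reaches exactly the line $\sigma=1$. We cross that line using reciprocity, a bilinear estimate and interpolation (§6).

## 2. Preliminaries

The letter $C$ denotes a large constant, which may change from line to line. It depends only on $K$ and $\Sigma$, and **never on $\varepsilon$**. Implied constants may depend on $K,\Sigma,\varepsilon$. Where $g$ and $\varphi$ occur, both kinds of constant may also depend on them.

We write $\|t\|$ for the largest modulus of an archimedean component of $t$, and $N\mathfrak a\sim L$ for $L\le N\mathfrak a<2L$.

For a function $F$ on $K_v$ put
$$\|F\|_*=\int_{K_v}\sup_{|t'|\ge|t|}|F(t')|\,dt .$$

**Lemma 1.** *If $F=\prod_vF_v$, with $F_v=1_{\mathcal O_v}$ for almost all $v$, then $\sum_{t\in K^\times}|F(t)|\ll\prod_v\|F_v\|_*$.*

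*Proof.* The majorant defining $\|F_v\|_*$ is a positive superposition of indicator functions of balls centred at $0$. So it suffices to show that, for an idele $\alpha$, there are $O(|\alpha|)$ elements $t\in K^\times$ with $|t|_v\le|\alpha|_v$ for all $v$.

If there is such an element, we divide by it and so assume $|\alpha|_v\ge1$ for all $v$. The translates by these $t$ of a fixed small neighbourhood of $0$ in $\mathbb A$ are disjoint, and they lie in a set of volume $O(|\alpha|)$. ∎

By Fatou's lemma the bound extends to convergent infinite products. It also shows that a fractional ideal $\mathfrak a$ has $O(\operatorname{vol}(\mathcal B)/N\mathfrak a)$ non-zero points in any product $\mathcal B$ of archimedean balls centred at $0$.

The next lemma is the three lines theorem applied to $F(s)s^{-m}$.

**Lemma 2.** *Let $0<\varepsilon\le\eta\le1/2$. Suppose $F$ is holomorphic with $|F(s)|\le A_1|s|^m$ on $1-\eta\le\sigma\le1+\varepsilon$, and $|F(s)|\le A_0|s|^m$ on $\sigma=1+\varepsilon$. Then*
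$$|F(s)|\le A_0\max(1,A_1/A_0)^{2\varepsilon/\eta}|s|^m\qquad(|\sigma-1|\le\varepsilon).$$

**Poisson summation.** For a function $F(x,y)$, local or adelic, put
$$F^\flat(\xi,y)=\int F(x,y)\psi(\xi x)\,dx,\qquad \widehat F(\xi,\kappa)=\int F^\flat(\xi,y)\psi(\kappa y)\,dy .$$
For a Schwartz–Bruhat function $F$ on $\mathbb A^2$, Poisson summation in $x$ and then in $y$ gives
$$\sum_{x\in K,\ y\in K^\times}F(x,y)=\Lambda_0(F)+\Lambda_1(F)+\Lambda_2(F)-\Lambda_3(F).\tag{3}$$
Here, with all variables running over $K^\times$,
$$\Lambda_0=\sum_yF^\flat(0,y),\quad\Lambda_1=\sum_\xi\widehat F(\xi,0),\quad\Lambda_2=\sum_{\xi,\kappa}\widehat F(\xi,\kappa),\quad\Lambda_3=\sum_\xi F^\flat(\xi,0).$$

For $F$ on $K_v^2$ define
$$\|F\|_{(0)}=\|F^\flat(0,\cdot)\|_*,\qquad\|F\|_{(1)}=\|\widehat F(\cdot,0)\|_*,$$
$$\|F\|_{(2)}=\big\|\kappa\mapsto\|\widehat F(\cdot,\kappa)\|_*\big\|_*,\qquad\|F\|_{(3)}=\|F^\flat(\cdot,0)\|_* .$$
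All four equal $1$ for the indicator function of $\mathcal O_{\mathfrak p}^2$ when $\mathfrak p\notin\Sigma$. Lemma 1 gives
$$\Lambda_i\Big(\prod_vF_v\Big)\ll\prod_v\|F_v\|_{(i)},\tag{4}$$
even with absolute values inside the sums.

**Test functions.** Let $S\supset\Sigma$ be finite and $M\ge2$. A function $\Phi$ on $K_S^2$ has *complexity at most $M$* if the following hold.

- There is an integral ideal $\mathfrak m$ with $N\mathfrak m\le M$ whose prime factors are exactly the finite places of $S$. At those places $\Phi$ is supported on $x,y\in\mathfrak m^{-1}$ and is periodic modulo $\mathfrak m$.
- At the infinite places $\Phi$ is smooth and supported on $\|x\|,\|y\|\le M$. Its derivatives of order at most $10n$ are bounded by $M$.

Let $\mathfrak D$ be the different. At the finite places, $\widehat\Phi$ is then supported on $(\mathfrak m\mathfrak D)^{-1}$ and periodic modulo $\mathfrak m$. Integration by parts gives
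$$\widehat\Phi(\xi,\kappa),\ \nabla\widehat\Phi(\xi,\kappa)\ll M^C(1+\|\xi\|+\|\kappa\|)^{-10n},\tag{5}$$
and similarly for $\Phi^\flat$. Hence (4) holds for $\Phi\prod_{v\notin S}F_v$, with $M^C$ in place of the factors at $S$.

## 3. The local heights and an upper bound

Define two index sets in $\mathbb Z^2$:
$$\mathcal I=\{(a,b):a\ge0,\ b\ge-a\},\qquad\mathcal J=\{(a,b):a\ge1,\ 0\le b<2a\}\subset\mathcal I .$$
Put
$$j=j(a,b)=\max(2a+b,2b),\qquad\ell=j-a-b=\max(a,b-a).$$
On $\mathcal I$ we have
$$a\le\ell,\qquad|b|\le2\ell,\qquad\ell\le j\le4\ell .\tag{6}$$
Each value $\ell\ge1$ is taken $O(\ell)$ times, and $\ell=0$ only at $(0,0)$.

At a finite place let $\gamma=1_{\mathcal O_v}$. At an infinite place let $\gamma$ be the standard Gaussian, and set $p=2$. In both cases choose $\varpi\in K_v$ with $|\varpi|=1/p$. For $a\ge0$ define
$$Y_{a,b}=\gamma(\varpi^ax)\gamma(\varpi^by),\qquad Z_{a,b}=\gamma(\varpi^ax)\gamma(\varpi^bz),$$
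and let $Y_{-1,b}=0$. With $\langle t\rangle=\max(1,|t|)$ we have $H_v=\max(\langle x\rangle,|y|\langle z\rangle)$.

**Lemma 3.** *Put $\lambda_{a,b}=p^{-sj(a,b)}-p^{-sj(a,b+1)}$. At a finite place, for $\sigma>0$,*
$$H_v^{-s}=\sum_{\mathcal I}\lambda_{a,b}(Y_{a,b}-Y_{a-1,b})+\sum_{\mathcal J}\lambda_{a,b}(Z_{a,b}-Z_{a-1,b}).\tag{7}$$
*At any place, each $(x,y)$ satisfies $|x|\ll p^a$ and $H_v\asymp p^{j(a,b)}$ for some pair $(a,b)$ such that either*

- *$(a,b)\in\mathcal I$ and $|y|\ll p^b$, or*
- *$(a,b)\in\mathcal J$, $|z|\ll p^b$ and $|y|\asymp p^{2a}$.*

*Proof.* In (7) only the $a$ with $p^a=\langle x\rangle$ contributes. The first sum telescopes to $\max(\langle x\rangle,\langle x\rangle^2|y|,|y|^2)^{-s}$.

If $\langle z\rangle\ge\langle x\rangle^2$, then $\langle z\rangle=\max(\langle x\rangle^2,|y|)$. So the first sum is $H_v^{-s}$, and the second vanishes.

Otherwise $|y|=|x|^2>1$. The first sum is then $|x|^{-4s}$, and the second is $(|x|^2\langle z\rangle)^{-s}-|x|^{-4s}$. This proves (7).

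For the last assertion choose $p^a\asymp\langle x\rangle$ and a small constant $c>0$. If $\langle z\rangle\ge c\langle x\rangle^2$, then $\langle z\rangle\asymp\max(\langle x\rangle^2,|y|)$, and we take $p^b\asymp\max(p^{-a},|y|)$. Otherwise $|y|\asymp p^{2a}$, and we take $p^b\asymp\langle z\rangle$. ∎

Lemma 3 and (6) show that, for $|\sigma-1|\le1/20$ and $|\upsilon|\le1/20$,
$$\int_{K_v^2}H_v^{-\sigma}|y|^{\upsilon}\,dx\,dy\ll\sum_{\mathcal I}p^{-7\ell/10}<\infty.\tag{8}$$

**Lemma 4.** *Let $a\ge0$, and let $F=Y_{a,b}$ with $b\in\mathbb Z$, or $F=Z_{a,b}$ with $b\ge0$. Uniformly in $v,a,b$,*
$$\|F\|_{(0)}\ll p^{a+b},\quad\|F\|_{(1)}\ll p^b,\quad\|F\|_{(3)}\ll1,\quad\|Y_{a,b}\|_{(2)}\ll1,\quad\|Z_{a,b}\|_{(2)}\ll p^a .$$

*Proof.* The bounds for $Y_{a,b}$ follow by scaling. Let $F=Z_{a,b}$.

We have $\widehat F(\xi,0)=\widehat Y_{a,b}(\xi,0)$, which bounds $\|F\|_{(1)}$. The function $F(\cdot,0)$ is either the indicator function of a ball or a dilate of a member of a bounded family of Schwartz functions. This bounds $\|F\|_{(3)}$.

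The set $\{x:|x|\le A_1,\ |x^2+y|\le A_2\}$ is empty unless $|y|\ll\max(A_1^2,A_2)$, and its measure is $\ll\min(A_1,A_2|y|^{-1/2})$. As a function of $y$, this measure has $*$-norm $\ll A_1A_2$. A Gaussian is dominated by a rapidly convergent sum of indicator functions of balls, so the bound for $\|F\|_{(0)}$ follows at every place.

Finally, $\widehat F(\xi,\kappa)=p^b\widehat\gamma(\varpi^{-b}\kappa)\Gamma(\xi)$, where
$$\Gamma(\xi)=\int\gamma(\varpi^ax)\psi_v(\xi x-\kappa x^2)\,dx .$$
Put $\Xi=\max(p^{-a},p^a|\kappa|)$.

At a finite place, translating $x$ shows that $\Gamma$ is supported on $|\xi|\ll\Xi$. Expanding $|\Gamma|^2$ gives $\Gamma\ll\min(p^a,|\kappa|^{-1/2})$.

At a real place, the Gaussian integral gives
$$|\Gamma(\xi)|=(p^{-4a}+4\kappa^2)^{-1/4}\exp\Big(\frac{-\pi\xi^2}{p^{-2a}+4\kappa^2p^{2a}}\Big).$$
This is the same bound, with Gaussian decay beyond $\Xi$. At a complex place, a rotation makes $\kappa$ real, and $\Gamma$ splits into two real integrals of this kind.

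In all cases $\|\Gamma\|_*\ll\max(1,p^a|\kappa|^{1/2})$. Hence $\|F\|_{(2)}\ll\max(1,p^{a-b/2})\le p^a$. ∎

**Proposition 5.** *Put $\rho(P)=\max(1,|P|)$. For $\sigma>1$ we have $\sum_{P\in U(K)}\rho(P)^{1/4}H(P)^{-\sigma}<\infty$.*

*Proof.* We may take $g=0$. For $v\in\Sigma$, Lemma 3 and (6) give
$$\max(1,|x|,|y|)^{1/4}H_v^{-\sigma}\ll\sum_{\mathcal I}p^{\ell/2-j}Y_{a,b}+\sum_{\mathcal J}p^{\ell/2-j}Z_{a,b}.$$
For $\mathfrak p\notin\Sigma$, (7) gives
$$H_{\mathfrak p}^{-\sigma}\le\sum_{\mathcal I}p^{-\sigma j}Y_{a,b}+\sum_{\mathcal J}p^{-\sigma j}Z_{a,b}.$$
Multiply out, and apply (3) and (4) to each term.

Since $a+b\ge0$, all the local norms are $\ll p^{a+b}=p^{j-\ell}$ by Lemma 4. So a place in $\Sigma$ contributes $\ll\sum_{\mathcal I} p^{-\ell/2}\ll1$, and a prime outside $\Sigma$ contributes $1+O(p^{-\sigma})$. The product converges. ∎

## 4. Compactly supported weights

Let $\phi$ be a function on $K_\Sigma^2$ of complexity at most $M$. Put
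$$f_s=\phi\prod_{\mathfrak p\notin\Sigma}H_{\mathfrak p}^{-s},\qquad\mathcal Z_\phi(s)=\sum_{P\in U(K)}f_s(P).$$
Call a function of $s$ *tame* if its product with $s-1$ extends holomorphically to a strip $|\sigma-1|\le\delta_1$ and is $O((M|s|)^C)$ there. Here $\delta_1>0$ must be independent of $\phi$.

**Proposition 6.** *With $\mathcal M_\phi$ as in (17), the function $\mathcal Z_\phi-\mathcal M_\phi$ is tame.*

The proof occupies §§4–6. For $\sigma>2$, formula (7) expands $f_s$ as a series of Schwartz–Bruhat functions. The series converges absolutely in $L^1(\mathbb A^2)$ and in $L^1$ of each rational line $y=\text{const}$. By (4) and Lemma 4 we may apply (3) term by term, so
$$\mathcal Z_\phi(s)=\Lambda_0(f_s)+\Lambda_1(f_s)+(\Lambda_2-\Lambda_3)(f_s).\tag{9}$$
The same bounds continue each term holomorphically to $\sigma>1$.

**The term $\Lambda_1(f_s)$ is tame.** By (7),
$$\int H_{\mathfrak p}^{-s}\,dy=\sum_{a\ge0}\beta_a1_{\langle x\rangle=p^a},\qquad\beta_a=\sum_{b\ge-a}\lambda_{a,b}p^b+\sum_{0\le b<2a}\lambda_{a,b}p^b .$$
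For $\sigma\ge19/20$ we have
$$\beta_0=\frac{1-p^{-2s}}{1-p^{1-2s}},\qquad|\beta_0|\gg1,\qquad\sum_{a\ge1}|\beta_a|\ll\sum_{\mathcal I,\ a\ge1}p^{-a-4\ell/5}\ll p^{-9/5}.$$
The Fourier transform of $1_{\langle x\rangle=p^a}$ has $*$-norm at most $2$. So after division by $\beta_0$, the local factor of $\widehat f_s(\cdot,0)$ differs from $1_{\mathcal O_{\mathfrak p}}$ by $O(p^{-9/5})$ in $*$-norm. By Lemma 1, $\Lambda_1(f_s)$ equals $\zeta(2s-1)/\zeta(2s)$ times a holomorphic function that is $O(M^C)$. Hence it is tame.

At $s=1$ we have $\beta_a=p^{-2a}\big(5a(1-1/p)+1+1/p\big)$. Summing over $a$ gives
$$\int_{K_{\mathfrak p}^2}H_{\mathfrak p}^{-1}\,dx\,dy=1+\frac7p+\frac1{p^2}.\tag{10}$$

## 5. The main term

In this section $|\sigma-1|\le1/20$, and $u$ is a complex variable with $\Re u=1+\upsilon$ and $|\upsilon|\le1/20$.

Put $I(y)=\int_{\mathbb A}f_s(x,y)\,dx$, so that $\Lambda_0(f_s)=\sum_{y\in K^\times}I(y)$. Let $d^\times y=dy/|y|$ at places in $\Sigma$, and $d^\times y=(1-1/p)^{-1}dy/|y|$ elsewhere. The norm-one idele class group then has volume $r_\Sigma$, by Tate's residue formula [T].

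Let $\chi$ run over the unitary idele class characters that are trivial on the diagonal archimedean $\mathbb R_{>0}$. We study
$$\widetilde I(\chi,u)=\int_{\mathbb A^\times}I(y)\chi(y)|y|^u\,d^\times y=\widetilde\phi(\chi,u)\prod_{\mathfrak p\notin\Sigma}\widetilde I_{\mathfrak p},$$
where
$$\widetilde\phi(\chi,u)=\int_{K_\Sigma^2}\phi(x,y)\prod_{v\in\Sigma}\chi_v(y)|y|_v^{u-1}\,dx\,dy .$$

### The local factors

Put $\theta=\chi_{\mathfrak p}(\varpi)p^{-u}$. Let $m_0=1$ and $m_a=p^a(1-1/p)$ for $a\ge1$.

On the support of a $\mathcal J$-term of (7) we have $|x|=p^a$ and $y\in-x^2(1+\mathfrak p^{2a-b})$. So for unramified $\chi_{\mathfrak p}$,
$$\widetilde I_{\mathfrak p}=\frac1{1-\theta}\sum_{\mathcal I}\lambda_{a,b}m_a\theta^{-b}+\sum_{\mathcal J}\lambda_{a,b}p^{b-a}\theta^{-2a}.\tag{11}$$

The height $H_{\mathfrak p}$ is invariant under $(x,y)\mapsto(tx,t^2y)$ for units $t$. Hence $\widetilde I_{\mathfrak p}=0$ if $\chi_{\mathfrak p}^2$ is ramified.

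In the remaining case $\chi_{\mathfrak p}$ is the quadratic character on units. Then $\widetilde I_{\mathfrak p}$ is $\chi_{\mathfrak p}(-1)$ times the second sum in (11). Let $\mathfrak f$ be the product of the primes $\mathfrak p\notin\Sigma$ at which this happens.

By (6), the term $(a,b)$ in either sum is $O(p^{-7\ell/10})$. Keeping the terms with $\ell\le1$, we find for unramified $\chi_{\mathfrak p}$ that
$$\widetilde I_{\mathfrak p}=1+p^{1-2s}+(1+p^{1-s})\theta+(p^{-2s}+p^{1-3s})\theta^{-1}+(p^{1-4s}+p^{-1-2s}+p^{-3s})\theta^{-2}+O(p^{-7/5}).$$
Each of the eight displayed monomials is $O(p^{-7/10})$. The integral $\widetilde I$ converges absolutely for $1<\Re u<\sigma$, and there
$$\begin{aligned}\widetilde I(\chi,u)={}&\widetilde\phi(\chi,u)\,G_\chi(s,u)\,\zeta(2s-1)\,L(u,\chi)\,L(s+u-1,\chi)\\&\times L(2s-u,\bar\chi)\,L(3s-1-u,\bar\chi)\\&\times L(4s-1-2u,\bar\chi^2)\,L(2s+1-2u,\bar\chi^2)\,L(3s-2u,\bar\chi^2).\end{aligned}\tag{12}$$
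The Euler product $G_\chi$ defined by this identity is holomorphic on the whole region $|\sigma-1|,|\upsilon|\le1/20$. At $\mathfrak p\mid\mathfrak f$ the two terms of $\mathcal J$ with $a=1$ control the size, so
$$G_\chi(s,u)\ll N\mathfrak f^{\,-1+2\upsilon+\max(2(1-\sigma),\,3(1-\sigma))+\varepsilon}.\tag{13}$$

### The sum over characters

Let $q_\infty(\chi,t)$ be $1$ plus the largest modulus of an archimedean parameter (radial or angular) of $\chi|\cdot|^{it}$. Integration by parts gives
$$\widetilde\phi(\chi,u)\ll M^Cq_\infty(\chi,\Im u)^{-10n}.\tag{14}$$
Moreover $\widetilde\phi(\chi,u)=0$ unless the $\Sigma$-part of the conductor of $\chi$ divides $\mathfrak m^2$. So for given $\mathfrak f$ there are at most $M^2$ possible restrictions of $\chi$ to $\prod_{\mathfrak p}\mathcal O_{\mathfrak p}^\times$.

The characters with a given restriction form a coset of the group of characters unramified at all finite places. By Dirichlet's unit theorem and the finiteness of the class group,
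$$\sum_{\chi\text{ in a coset}}\int_{\mathbb R}q_\infty(\chi,t)^{-n-1}dt\ll1,\tag{15}$$
uniformly in the coset.

Suppose first that $1<\Re u<\sigma\le1+1/200$. By Lemmas 1 and 4, $\sum_{y\in K^\times}I(\alpha y)$ converges locally uniformly in the idele $\alpha$, so it is continuous. By (13)–(15), its Mellin transform $\widetilde I$ is absolutely summable and integrable. Fourier inversion on the idele class group therefore gives
$$\Lambda_0(f_s)=\frac1{2\pi i\,r_\Sigma}\sum_\chi\int\widetilde I(\chi,u)\,du.\tag{16}$$

Move each contour to $\Re u=19/20$. The last five $L$-functions in (12) remain in their half-planes of absolute convergence. The only poles crossed are at $u=1$ and $u=2-s$, for $\chi=1$. They contribute
$$\begin{aligned}\mathcal M_\phi(s)={}&\widetilde\phi(1,1)\,G_1(s,1)\,\zeta(s)\zeta(2s-1)^3\zeta(3s-2)^2\zeta(4s-3)\\&+\widetilde\phi(1,2-s)\,G_1(s,2-s)\,\zeta(2-s)\zeta(2s-1)\zeta(3s-2)\\&\qquad\times\zeta(4s-3)^2\zeta(5s-4)\zeta(6s-5).\end{aligned}\tag{17}$$

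On the new contour, allow $|\sigma-1|\le1/200$. The last five $L$-functions are bounded there. For the first two we use the convexity bound [R]:
$$L(\beta+it,\chi)\ll\big(N(\operatorname{cond}\chi)\,q_\infty(\chi,t)^n\big)^{(1-\beta)/2+\varepsilon}\qquad(0.9\le\beta\le0.96).$$
The total exponent of $N\mathfrak f$ is at most
$$-1.085+0.025+0.0275+3\varepsilon<-1 .$$
By (14) and (15), the shifted sum converges absolutely and uniformly on compact sets, once the factor $\zeta(2s-1)$ is taken out, and it is $O((M|s|)^C)$. Therefore **$\Lambda_0(f_s)-\mathcal M_\phi(s)$ is tame.**

On the same strip, $(s-1)^7\mathcal M_\phi(s)$ is holomorphic and $O((M|s|)^C)$. By (10),
$$G_1(1,1)=\prod_{\mathfrak p\notin\Sigma}(1-1/p)^7(1+7/p+1/p^2).$$
Finally,
$$\lim_{s\to1}(s-1)^7\mathcal M_\phi(s)=\Big(\frac1{288}-\frac1{2880}\Big)r_\Sigma^7\,G_1(1,1)\int\phi=\frac{r_\Sigma^7\,G_1(1,1)}{320}\int\phi.\tag{18}$$

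## 6. The non-zero frequencies

To finish the proof of Proposition 6 we must show that $(\Lambda_2-\Lambda_3)(f_s)$ is tame.

### 6.1. The three critical terms

For $\mathfrak p\notin\Sigma$ put
$$\mathcal D=Y_{0,-1}-p^{-1}Y_{0,0},\qquad\mathcal E=Y_{1,-1}-p^{-1}Y_{1,0},\qquad\mathcal Q=Z_{1,0}-p^{-1}Z_{1,1}.$$
Their Fourier transforms are
$$\widehat{\mathcal D}=p^{-1}1_{|\xi|\le1,\,|\kappa|=p},\qquad\widehat{\mathcal E}=1_{|\xi|\le1/p,\,|\kappa|=p},\qquad\widehat{\mathcal Q}=1_{|\xi|\le p,\,|\kappa|=1}\,\psi_{\mathfrak p}\Big(\frac{\xi^2}{4\kappa}\Big).\tag{19}$$
For the last formula, complete the square and use $\int_{|x|\le p}\psi_{\mathfrak p}(-\kappa x^2)\,dx=1$ for a unit $\kappa$.

Thus $\|\mathcal D\|_{(2)}=\|\mathcal E\|_{(2)}=1$ and $\|\mathcal Q\|_{(2)}=p$. On the line $y=0$, each of the three functions is $1-1/p$ times the indicator function of a ball. So each has $\|\cdot\|_{(3)}\le1$.

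Expand (7) into monomials and write
$$H_{\mathfrak p}^{-s}=Y_{0,0}-p^{-s}\mathcal D+p^{-s}\mathcal E+p^{-2s}\mathcal Q+\sum c\,p^{-is}F.\tag{20}$$
In the *remainder terms* $c\,p^{-is}F$, the exponent $i$ is a positive integer and $c\in\{\pm1,\pm p^{-1}\}$. There are $O(i)$ terms for each $i$. Each $F$ is some $Y_{a,b}$ or $Z_{a,b}$; it is supported on $x,y\in\mathfrak p^{-i}$ and is periodic modulo $\mathfrak p^i$.

With $\nu(F)=\max(1,\|F\|_{(2)},\|F\|_{(3)})$, we have
$$|c|\,\nu(F)\,p^{-i}\ll p^{-\max(2,\,i/2)}.\tag{21}$$
This follows from Lemma 4 in three cases.

- The only monomials of (7) with $i\le1$ are $Y_{0,0}$, $p^{-s}Y_{1,-1}$ and $-p^{-s}Y_{0,-1}$, and these have been removed. This settles the $Y$-terms.
- A monomial $\pm p^{-is}Z_{a,b}$ has $2a\le i$. So it satisfies (21) unless $(a,i)=(1,2)$. That exception is $p^{-2s}Z_{1,0}$, which has been removed.
- The compensating terms $p^{-1-s}Y_{1,0}$, $-p^{-1-s}Y_{0,0}$ and $p^{-1-2s}Z_{1,1}$ satisfy (21) directly.

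Let $\omega$ denote a choice of one remainder term at each prime of a finite set. Put
$$c_\omega=\prod c,\qquad\nu_\omega=\prod\nu(F),\qquad R_\omega=\prod p^i,\qquad\phi_\omega=\phi\prod F .$$
Then $\phi_\omega$ has complexity at most $MR_\omega$, and (21) gives
$$\sum_\omega|c_\omega|\,\nu_\omega R_\omega^{-4/5}=\prod_{\mathfrak p\notin\Sigma}\big(1+O(p^{-6/5})\big)<\infty.\tag{22}$$

Now let $\Phi$ be any function on $K_S^2$ of complexity at most $M$. Below, $\mathfrak d,\mathfrak e,\mathfrak q$ are always integral ideals whose product is squarefree and prime to $S$.

Let $\Phi_{\mathfrak d,\mathfrak e,\mathfrak q}$ be the adelic function with factor $\Phi$ at $S$, factors $\mathcal D,\mathcal E,\mathcal Q$ at the primes dividing $\mathfrak d,\mathfrak e,\mathfrak q$ respectively, and factor $Y_{0,0}$ elsewhere. Define
$$\Delta(\mathfrak d,\mathfrak e,\mathfrak q)=(\Lambda_2-\Lambda_3)(\Phi_{\mathfrak d,\mathfrak e,\mathfrak q}),\qquad W(\Phi,L;s)=\sum_{N(\mathfrak{de})\sim L}\ \sum_{\mathfrak q}\frac{\mu(\mathfrak d)\,\Delta(\mathfrak d,\mathfrak e,\mathfrak q)}{N(\mathfrak{de})^s\,N\mathfrak q^{2s}} .$$
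By (4),
$$\Lambda_2(\Phi_{\mathfrak d,\mathfrak e,\mathfrak q})\ll M^CN\mathfrak q,\qquad\Lambda_3(\Phi_{\mathfrak d,\mathfrak e,\mathfrak q})\ll M^C.\tag{23}$$

For $\Phi=\phi_\omega$, with $M$ bounding the complexity of $\phi$, (4) gives the sharper bound $\Delta\ll M^C\nu_\omega N\mathfrak q$. Hence
$$W(\phi_\omega,L;s)\ll M^C\nu_\omega\qquad(\sigma=1+\varepsilon).\tag{24}$$
For $\sigma>1$ we also obtain the absolutely convergent expansion
$$(\Lambda_2-\Lambda_3)(f_s)=\sum_\omega c_\omega R_\omega^{-s}\sum_{L=1,2,4,\dots}W(\phi_\omega,L;s).\tag{25}$$

### 6.2. Continuation with a polynomial loss

**Lemma 7.** *The function $(s-1)W(\Phi,L;s)$ is holomorphic and $O((ML|s|)^C)$ on $7/8\le\sigma\le2$.*

*Proof.* Absorbing the factors at $\mathfrak{de}$ into $\Phi$ multiplies its complexity by at most $2L$. So it suffices to treat $\mathfrak d=\mathfrak e=(1)$.

Let $F=\Phi_{1,1,\mathfrak q}$ and $F'(x,z)=F(x,z-x^2)$. Define $\Phi'$ in the same way; it has complexity $O(M^C)$. For $x,\kappa\in K$ we have $\psi(\kappa x^2)=1$. So two applications of Poisson summation give
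$$\sum_{\xi\in K}\widehat F(\xi,\kappa)=\sum_{x\in K}\int F(x,y)\psi(\kappa y)\,dy=\sum_{\xi\in K}\widehat{F'}(\xi,\kappa).$$
Hence
$$\Lambda_2(F)=\sum_{\kappa\ne0}\widehat{F'}(0,\kappa)+\Lambda_2(F')-\sum_{\kappa\ne0}\widehat F(0,\kappa).$$

At $\mathfrak p\mid\mathfrak q$ the factor of $\widehat{F'}$ is $p\,1_{|\xi|\le1/p,\,|\kappa|=1}$. By this, (19) and Lemma 1, the last two terms are $O(M^C)$. With (23) we get
$$\Delta(1,1,\mathfrak q)=N\mathfrak q\sum_{0\ne\kappa\in\mathcal O_S,\ (\kappa,\mathfrak q)=1}\widehat{\Phi'}(0,\kappa)+O(M^C),$$
where $\mathcal O_S$ is the ring of $S$-integers.

The error term contributes a holomorphic function of size $O(M^C)$ to $W$. The main term contributes
$$\frac{\zeta(2s-1)}{\zeta(4s-2)}\sum_{0\ne\kappa\in\mathcal O_S}\widehat{\Phi'}(0,\kappa)\prod_{\substack{\mathfrak p\notin\Sigma\\ \mathfrak p\in S\text{ or }\mathfrak p\mid\kappa}}(1+p^{1-2s})^{-1}.$$
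Each factor of the product has modulus at most $p^2$. So the product is $\ll M^C(1+\|\kappa\|)^{2n}$ on the support of $\widehat{\Phi'}$. By (5) the sum is holomorphic and $O(M^C)$. ∎

### 6.3. A bilinear estimate

**Lemma 8.** *There is $c>0$, independent of $\varepsilon$, with the following property. For $L,Q\ge1$ and any coefficients $\alpha,\beta$ of modulus at most $1$,*
$$\sum_{N(\mathfrak{de})\sim L}\ \sum_{N\mathfrak q\sim Q}\alpha(\mathfrak d,\mathfrak e)\,\beta(\mathfrak q)\,\Delta(\mathfrak d,\mathfrak e,\mathfrak q)\ll M^CL^{1-c}Q^{2+\varepsilon}.$$

*Proof.* By (23) we may assume $L\ge2$. There are $O(QL\log L)$ triples $(\mathfrak d,\mathfrak e,\mathfrak q)$. Write $F=\Phi_{\mathfrak d,\mathfrak e,\mathfrak q}$.

**The case $Q\le L^{1/6}$.** Since $\mathfrak{de}\ne(1)$, formula (19) gives $\Lambda_1(F)=0$. Undoing the Poisson summation in $y$, we get
$$\Delta=\sum_{y\ne0}\sum_{\xi\ne0}F^\flat(\xi,y).$$
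Only $y\in\mathfrak m^{-1}\mathfrak q^{-2}$ with $\|y\|\le M$ occur, and there are $O(M^CQ^2)$ of these. Fix one, and consider the $*$-norms in $\xi$ of the local factors of $F^\flat$.

- At $\mathfrak p\mid\mathfrak q$ the factor is at most $p$ in modulus and is supported on $|\xi|\le p$. Its norm is at most $p^2$.
- At $\mathfrak p\mid\mathfrak{de}$ the norm is at most $1$ if $\mathfrak p\mid y$, and at most $1/p$ otherwise.

Because $y\ne0$, the product of the primes of $\mathfrak{de}$ dividing $y$ has norm $\ll M^CQ^2$. Lemma 1 now gives $\Delta\ll M^CQ^6/L$. The whole sum is therefore
$$\ll M^CQ^7\log L\le M^CQ^2L^{5/6}\log L .$$

**The case $Q>L^{1/6}$.** By (23), $\Lambda_3$ contributes $\ll M^CQL\log L\le M^CQ^2L^{5/6}\log L$. It remains to treat $\Lambda_2$.

Split the sum into $O(\log L)$ ranges $N\mathfrak d\sim D$, $N\mathfrak e\sim E$, with $DE\asymp L$. Let $T\in[1,L]$ be a parameter.

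*Step 1: reciprocity.* For each integral ideal $\mathfrak a$ prime to $\Sigma$, fix $a\in\mathcal O_K$ with $(a)=\mathfrak a\mathfrak c$, where $\mathfrak c$ divides a fixed ideal supported in $\Sigma$. Multiplying by a unit, we make all conjugates of $a$ of size $\asymp N\mathfrak a^{1/n}$. Let $d,e,q$ correspond in this way to $\mathfrak d,\mathfrak e,\mathfrak q$.

By (19), the frequencies occurring in $\Lambda_2(F)$ are
$$\xi=\frac{eh}q,\qquad\kappa=\frac k{de},\qquad h,k\in\mathfrak l\setminus\{0\},\quad(k,\mathfrak{deq})=1 .$$
Here $\mathfrak l=(\mathfrak c_0\mathfrak m)^{-1}$ for a fixed integral ideal $\mathfrak c_0$ supported in $\Sigma$. Factor $k\mathfrak l^{-1}=\mathfrak s\mathfrak k$, with $\mathfrak s$ supported in $S$ and $\mathfrak k$ prime to $S$.

The number $\xi^2/4\kappa=de^3h^2/(4kq^2)$ is integral away from $S$, $\mathfrak q$ and $\mathfrak k$. Since $\psi$ is trivial on $K$,
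$$\Lambda_2(F)=\frac1{N\mathfrak d}\sum_{h,k}V\Big(\frac{eh}q,\frac k{de}\Big)\,\psi_{\mathfrak k}\Big(-\frac{de^3\,(h/q)^2}{4k}\Big),\tag{26}$$
where
$$\psi_{\mathfrak k}=\prod_{\mathfrak p\mid\mathfrak k}\psi_{\mathfrak p},\qquad V(\xi,\kappa)=\widehat\Phi(\xi,\kappa)\prod_{v\in S}\psi_v\Big(-\frac{\xi^2}{4\kappa}\Big).$$

*Step 2: truncation.* Call $h$ *good* if $\|h\|\le T(Q/E)^{1/n}$. Call $k$ *good* if $N\mathfrak s\le T$ and all conjugates of $k$ have modulus between $T^{-1}L^{1/n}$ and $TL^{1/n}$. By Lemma 1,
$$\#\{\text{good }h\}\ll MT^nQ/E,\qquad\#\{\text{good }k\}\ll MT^nL.\tag{27}$$

By (5),
$$V\ll M^C\big(1+\|h\|(E/Q)^{1/n}\big)^{-n-1}\big(1+\|k\|L^{-1/n}\big)^{-n-1}.$$
We sum the two weights using Lemma 1 on dyadic boxes.

- The $h$-weight sums to $O(MQ/E)$. The $h$ that are not good contribute $O(MQ/(ET))$.
- The $k$-weight sums to $O(ML)$. The $k$ that violate an archimedean condition contribute $O(ML/T)$.
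- The $k$ with a given $\mathfrak s$ contribute $O(ML/N\mathfrak s)$, and
$$\sum_{N\mathfrak s>T}N\mathfrak s^{-1}\le T^{-1/2}\prod_{\mathfrak p\in S}(1-p^{-1/2})^{-1}\le M^2T^{-1/2}.$$

So restricting (26) to good $h$ and $k$ costs $O(M^CQT^{-1/2})$ per triple.

*Step 3: separation of variables.* Fix a good $k$. At the finite places of $S$, the denominators of $\xi$, $\kappa$ and $\xi^2/4\kappa$ divide a fixed multiple of $\mathfrak m^2\mathfrak s$. So at these places the weight $V$ in (26) depends on $d,e$ only modulo $\mathfrak c_1\mathfrak m^2\mathfrak s$, for a fixed ideal $\mathfrak c_1$ supported in $\Sigma$.

Partition the pairs $(d,e)$ into $O((MT)^C)$ classes. Each class has a representative $(d_0,e_0)$, and its members satisfy
$$(d,e)\equiv(d_0,e_0)\bmod\mathfrak c_1\mathfrak m^2\mathfrak s,\qquad\|d/d_0-1\|,\ \|e/e_0-1\|\le T^{-2n-4}.$$

For good $h$ we have $\|\xi\|,\|\kappa\|\ll T$ and $\|\xi^2/\kappa\|\ll T^3$. By (5), replacing $(d,e)$ with $(d_0,e_0)$ inside $V$ changes $V$ by $O(M^CT^{-2n-1})$. After summing over good $h,k$ by (27), this costs $O(M^CQ/T)$ per triple.

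For fixed $k$ and a fixed class, we are left with $D^{-1}$ times a sum
$$\mathcal B=\sum_{(d,e)}\ \sum_{\substack{(q,h)\\(\mathfrak q,\mathfrak{de})=1}}\alpha'(d,e)\,\beta'(q,h)\,\psi_{\mathfrak k}\Big(-\frac{de^3\,(h/q)^2}{4k}\Big).$$
Here $\alpha'\ll1$ and $\beta'\ll M^C$. The conditions $(\mathfrak{de},\mathfrak k)=1$ and $(\mathfrak q,\mathfrak k)=1$ are absorbed into these coefficients.

*Step 4: the bilinear form.* The pairing $\psi_{\mathfrak k}(-t_1t_2/4k)$ on $\mathcal O_K/\mathfrak k$ is perfect. Cauchy–Schwarz and Parseval give Vinogradov's classical bound
$$\Big|\sum_{t_1,t_2\bmod\mathfrak k}A_{t_1}A'_{t_2}\,\psi_{\mathfrak k}(-t_1t_2/4k)\Big|\le N\mathfrak k^{1/2}\|A\|_2\|A'\|_2 .$$

Detect the condition $(\mathfrak q,\mathfrak{de})=1$ by Möbius inversion over common divisors $\mathfrak g$. Apply the bound for each $\mathfrak g$, then use Cauchy–Schwarz in $\mathfrak g$ and the divisor bound. Since $N\mathfrak k\ll MT^nL$, this gives
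$$\mathcal B\ll(MT)^C(LQ)^\varepsilon L^{1/2}\,\mathcal N_1(k)^{1/2}\mathcal N_2(k)^{1/2},$$
where, with all variables in their ranges,
$$\mathcal N_1(k)=\#\{de^3\equiv d'e'^3\bmod\mathfrak k\},\qquad\mathcal N_2(k)=\#\{(hq')^2\equiv(h'q)^2\bmod\mathfrak k\}.$$

*Step 5: averaging over $k$.* A given $\mathfrak k$ arises from $O(T^2)$ good $k$. Indeed, there are $O(T)$ choices of $\mathfrak s$, and then $O((\log2T)^n)$ good generators by the unit theorem.

If the two sides of one of the congruences are unequal, then $\mathfrak k$ divides a non-zero integral ideal of norm $\ll(MLQ)^C$. Such a tuple is therefore counted for $O(T^2(MLQ)^\varepsilon)$ good $k$.

It remains to count the equalities. Since $\mathfrak{de}$ and $\mathfrak d'\mathfrak e'$ are squarefree, $de^3=d'e'^3$ forces $(d,e)=(d',e')$. If $hq'=\pm h'q$ and $(h,q')$ is given, then $\mathfrak q$ divides $hq'\mathfrak l^{-1}$, and $\mathfrak q$ determines $h'$ up to sign.

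Put $\Pi=Q^2/E$. With (27) we obtain
$$\sum_k\mathcal N_1(k)\ll(MT)^C(LQ)^\varepsilon L^2,\qquad\sum_k\mathcal N_2(k)\ll(MT)^C(LQ)^\varepsilon L\Pi^2\Big(\frac1\Pi+\frac1L\Big).$$
If any good $h$ exists, (27) forces $1/\Pi\ll MT^n/Q$. Since $Q>L^{1/6}$, the last bracket is $\ll MT^nL^{-1/6}$.

Sum over the classes and apply Cauchy–Schwarz in $k$. The terms $D^{-1}\mathcal B$ contribute
$$\ll(MT)^C(LQ)^\varepsilon D^{-1}L^2\,\Pi\,L^{-1/12}\ll(MT)^C(LQ)^\varepsilon LQ^2\,L^{-1/12}.$$
Together with Steps 2 and 3, the total contribution of $\Lambda_2$ is
$$\ll M^C(LQ)^\varepsilon LQ^2\big(T^{-1/2}+T^CL^{-1/12}\big).$$
Take $T=L^{1/(24C)}$ and $c=1/(96C)$. We may assume $\varepsilon\le c$, and the lemma follows. ∎

### 6.4. End of the proof of Proposition 6

Apply Lemma 8 to $\phi_\omega$ and sum over dyadic $Q$. On $\sigma=1+\varepsilon$ this gives
$$W(\phi_\omega,L;s)\ll(MR_\omega)^CL^{-c}.$$
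Take the geometric mean of this bound, with weight $1/(20C)$, and (24). We get
$$W(\phi_\omega,L;s)\ll M^C\nu_\omega R_\omega^{1/20}L^{-c_1}\qquad(\sigma=1+\varepsilon),$$
where $c_1=c/(20C)$ is independent of $\varepsilon$.

Now combine this with Lemma 7, using Lemma 2 with $\eta=1/8$. The interpolation loses a factor $(MR_\omega L)^{C\varepsilon}$. Fixing $\varepsilon\le1/10$ small enough, we obtain
$$(s-1)W(\phi_\omega,L;s)\ll(M|s|)^C\nu_\omega R_\omega^{1/10}L^{-c_1/2}\qquad(|\sigma-1|\le\varepsilon).$$

By (22), the series (25) multiplied by $s-1$ converges on this strip and is $O((M|s|)^C)$. So $(\Lambda_2-\Lambda_3)(f_s)$ is tame. With (9) and the results of §§4–5, this proves Proposition 6. ∎

## 7. Proof of the Theorem

**Smoothing.** Let $w(P,s)=\varphi(P)H_\Sigma(P)^{-s}$, with $1/2\le\sigma\le2$. After increasing $A$, both $\varphi$ and $\log H_\Sigma$ satisfy (2). So, for $P,P'$ as in (2),
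$$H_\Sigma(P')\asymp H_\Sigma(P),\qquad w(P',s)-w(P,s)\ll|s|\,T^{-1}H_\Sigma(P)^{-\sigma}.\tag{28}$$

For $i\ge1$ let $T_i=8^i$. Choose a non-negative function $\eta_i$ of integral $1$ and complexity $O(T_i^C)$, supported on $|P|\le T_i^{-A}$. Put
$$w_i=(w\,1_{|P|\le T_i})*\eta_i,\qquad w_0=0,\qquad\phi_i=w_i-w_{i-1}.$$
Then $\phi_i(\cdot,s)$ has complexity $O(T_i^C)$, uniformly in $s$.

By (28) we have $w_i\ll H_\Sigma^{-\sigma}$ everywhere, and $w_i-w\ll|s|T_i^{-1}H_\Sigma^{-\sigma}$ when $|P|\le T_i/8$. Hence $w=\sum_i\phi_i$ and
$$\phi_i(P,s)\ll|s|\,\big(\rho(P)/T_i\big)^{1/4}H_\Sigma(P)^{-\sigma}.$$

Put $\mathcal Z_i(s)=\mathcal Z_{\phi_i(\cdot,s)}(s)$. Proposition 5 shows that $\mathcal Z(s)$ converges for $\sigma>1$, that $\mathcal Z=\sum_i\mathcal Z_i$ for $1<\sigma\le2$, and that
$$\mathcal Z_i(s)\ll|s|\,T_i^{-1/4}\qquad(\sigma=1+\varepsilon).\tag{29}$$

**Continuation.** The map $\phi\mapsto(s-1)^7\mathcal Z_\phi(s)$ is linear. By Proposition 6, it is bounded in the $C^{10n}$-norm on functions with fixed support and periodicity. The map $s\mapsto\phi_i(\cdot,s)$ is holomorphic for this norm. So $(s-1)^7\mathcal Z_i(s)$ is holomorphic and $O((T_i|s|)^C)$ on a strip $|\sigma-1|\le\delta_1$ independent of $i$.

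Apply Lemma 2 with $\eta=\delta_1$, using (29). For a small fixed $\varepsilon$ we get
$$(s-1)^7\mathcal Z_i(s)\ll|s|^C\,T_i^{-1/8}\qquad(|\sigma-1|\le\varepsilon).$$
Summing over $i$ proves part 1.

**The polar part.** By (8) and dominated convergence, $\sum_i(s-1)^7\mathcal M_{\phi_i}(s)$ converges to $(s-1)^7\mathcal M_w(s)$, uniformly near $s=1$. By Proposition 6, each function $(s-1)^7(\mathcal Z_i-\mathcal M_{\phi_i})$ vanishes to order at least $6$ at $s=1$. So does their sum, which proves part 3. By (18),
$$\lim_{s\to1}(s-1)^7\mathcal Z(s)=\tau/320 .$$

**Counting.** Let $\mathcal N(B)$ be the sum in part 2. It is non-decreasing because $\varphi\ge0$. Define $\mathcal P$ by
$$B\,\mathcal P(\log B)=\operatorname*{Res}_{s=1}\ \mathcal Z(s)B^s/s .$$
Its coefficient of degree $6$ is $\tau/(320\cdot6!)=\tau/230400$.

Fix an integer $m\ge C+2$, and let $0<\eta<1$. By Perron's formula,
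$$\frac1{2\pi i}\int_{(2)}\mathcal Z(s)\Big(\frac{e^{\pm\eta s}-1}{\pm\eta s}\Big)^m\frac{B^s}s\,ds$$
is the average of $\mathcal N(Be^{\pm(t_1+\dots+t_m)})$ over $(t_1,\dots,t_m)\in[0,\eta]^m$. The two signs therefore give an upper and a lower bound for $\mathcal N(B)$.

Moving the contour to $\sigma=1-\varepsilon/2$ shows that both integrals equal
$$B\,\mathcal P(\log B)+O\big(\eta B(\log B)^6+\eta^{-m}B^{1-\varepsilon/2}\big).$$
Taking $\eta=B^{-\varepsilon/(2m+2)}$ proves part 2. ∎

## References

- [BaD] S. Baier, U. Derenthal, *Quadratic congruences on average and rational points on cubic surfaces*, arXiv:1205.0373.
- [BT] V. Batyrev, Yu. Tschinkel, *Manin's conjecture for toric varieties*, J. Algebraic Geom. 7 (1998), 15–53.
- [BDW] C. Bernert, U. Derenthal, F. Wilsch, *Equidistribution and the torsor method*, arXiv:2607.14866.
- [Br] R. de la Bretèche, *Sur le nombre de points de hauteur bornée d'une certaine surface cubique singulière*, Astérisque 251 (1998), 51–77.
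- [BBD] R. de la Bretèche, T. D. Browning, U. Derenthal, *On Manin's conjecture for a certain singular cubic surface*, Ann. Sci. École Norm. Sup. 40 (2007), 1–50.
- [BD] T. D. Browning, U. Derenthal, *Manin's conjecture for a cubic surface with $\mathbf D_5$ singularity*, Int. Math. Res. Not. 2009, no. 14, 2620–2647; arXiv:0807.4733.
- [CT] A. Chambert-Loir, Yu. Tschinkel, *On the distribution of points of bounded height on equivariant compactifications of vector groups*, Invent. Math. 148 (2002), 421–452.
- [DF] U. Derenthal, C. Frei, *On Manin's conjecture for a certain singular cubic surface over imaginary quadratic fields*, arXiv:1311.2809.
- [FMT] J. Franke, Yu. Manin, Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989), 421–435.
- [L1] P. Le Boudec, *Manin's conjecture for a cubic surface with $2\mathbf A_2+\mathbf A_1$ singularity type*, arXiv:1105.3495.
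- [L2] P. Le Boudec, *Affine congruences and rational points on a certain cubic surface*, Algebra Number Theory 8 (2014), 1259–1296.
- [P] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995), 101–218.
- [R] H. Rademacher, *On the Phragmén–Lindelöf theorem and some applications*, Math. Z. 72 (1959), 192–204.
- [TT] S. Tanimoto, Yu. Tschinkel, *Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups*, arXiv:1104.0266.
- [T] J. Tate, *Fourier analysis in number fields and Hecke's zeta-functions*, in *Algebraic Number Theory* (Cassels and Fröhlich, eds.), 1967, 305–347.
- [Z] X. Zhao, *Counting rational points on Cayley's cubic surface*, arXiv:2611.14226.
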